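\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{dfn}{Definition}[section]
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\J{\mathcal J}\def\St{\mathcal S}\def\Pa{\mathcal P}
\def\V{\mathcal V}\def\F{\mathcal F}\def\g{\mathfrak g}
\def\ga{\gamma}\def\Ga{\Gamma}\def\th{\theta}
\def\MIN{\operatorname{MIN}}

\begin{document}
\title{Geometric Characteristic Submanifolds in all Codimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that in a closed real analytic manifold of non-positive curvature, all flats of maximal dimension lie in finitely many closed totally geodesic submanifolds of higher rank. The codimension is arbitrary, and the flats need not be closed or recurrent. If the fundamental group contains no $\Z^3$, this accounts for every flat, and we deduce Gromov's conjecture on negative Ricci curvature and simplicial volume for such manifolds.
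\end{abstract}

\section{Introduction}

The theorem of Jaco, Shalen \cite{JS} and Johannson \cite{Jo} describes all essential tori in a Haken 3-manifold at once: finitely many canonical Seifert pieces enclose them. Leeb and Scott \cite{LS} found the same picture for closed flat hypersurfaces in non-positively curved manifolds of any dimension. Their method depends on the way hypersurfaces cross. Flats of higher codimension need not meet at all, and it is natural to ask whether they too have an Enclosing Property.

Two classical results bear on this question for analytic metrics. Bangert and Schroeder \cite{BS} proved that if the universal cover contains a $k$-flat, then it contains a closed one. Schroeder \cite{S} proved that in dimension four all flats lie in finitely many closed totally geodesic submanifolds of higher rank. Here we prove the Enclosing Property for flats of maximal dimension in analytic manifolds of every dimension.

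Throughout, $M=\Ga\backslash X$ is a closed connected real analytic manifold of non-positive curvature, and $m$ is the largest dimension of a flat in its universal cover $X$. Call a complete totally geodesic submanifold $N\subseteq X$ {\em full} if each of its geodesics lies in an $m$-flat of $N$.

\medskip\noindent{\bf Enclosing Theorem.} {\em Suppose that $m\ge2$. Then every $m$-flat of $X$ lies in a maximal full submanifold. The maximal full submanifolds have cocompact stabilisers and fall into finitely many $\Ga$-orbits. Thus they cover a canonical finite family of closed, totally geodesically immersed manifolds of rank $m$ in $M$, and every $\pi_1$-injective map of the $m$-torus into $M$ is homotopic into one of them.}\medskip

By rank rigidity \cite{Ba,BuS}, each of these submanifolds of $X$ is a product of a Euclidean space, a symmetric space of non-compact type and Gromov hyperbolic Hadamard manifolds. They take the place of the Seifert pieces, although they may intersect. Graph manifolds show that for smooth metrics one cannot expect pieces without boundary. The theorem has two immediate consequences.

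\medskip\noindent{\bf Corollary.} {\em Suppose that $m\ge 2$. Then the closed $m$-flats are dense in the space of all $m$-flats. If the union of the $m$-flats has positive measure, then $X$ is a Riemannian product or a symmetric space.}\medskip

The second statement is a rank rigidity theorem which asks for a flat through every point rather than through every geodesic. It applies to a conjecture of Gromov, that non-positive sectional curvature and negative Ricci curvature force the simplicial volume $\|M\|$ to be positive. Connell, Ruan and Wang \cite{CRW} expect positivity for all analytic manifolds of rank one. They prove it when there is a flat hypersurface. Connell and Wang \cite{CW} obtain positivity from stronger curvature conditions at one point, and Kim, Lai and Wan \cite{KLW} characterise it in dimension four by the Euler characteristic.

\medskip\noindent{\bf Simplicial Volume Theorem.} {\em Suppose that $\Ga$ has no subgroup $\Z^3$. Then $\|M\|>0$ if and only if $X$ has no Euclidean factor. In particular, $\|M\|>0$ if the Ricci curvature is negative definite at one point.}\medskip

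We do not treat flats which lie in no $m$-flat, and Gromov's conjecture remains open for smooth metrics and for analytic metrics with 3-flats.

As in \cite{BS}, we regard the flats as a subanalytic set. This set may be singular, and the difficulty is that a whole family of flats might drain into its boundary and contain no recurrent flat. We exclude this by dimension theory at infinity. The argument is an induction, which also proves that in every subanalytic family of flats the stable and unstable dimensions agree. That statement is close in spirit to Zeghib's work on invariant submanifolds of Anosov flows \cite{Z}.

Section 2 collects background. Section 3 sets up the induction, and section 4 produces closed flats. Section 5 completes the induction and proves the Enclosing Theorem. Section 6 deals with simplicial volume.

\section{Preliminaries}

\noindent{\bf Non-positive curvature.} See \cite{Ba,BH} for standard facts. Until section 6 we assume $m\ge2$, and {\em flat} means $m$-flat. A flat is {\em closed} if its stabiliser acts cocompactly on it. We use affine notation $x+t\th$ in a flat. A {\em cap} $C$ is a small closed round disc of unit directions, and $\lambda C$ is the concentric cap with $\lambda$ times the radius. For an abelian subgroup $\Lambda\subset\Ga$, the centraliser acts cocompactly on the minimal set $\MIN(\Lambda)$ \cite[Lemma 2.1]{LS}.

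For a unit vector $v$, let $c_v$ be its geodesic and $v^+\in\partial X$ the forward endpoint. Put
$$\sigma(v,w)=d(c_v(1),c_w(1))-d(c_v(0),c_w(0)).$$
This function is uniformly continuous. Under the geodesic flow it increases to
$$\delta(v^+,w^+)=\lim_{t\to\infty} d(c_v(t),c_w(t))/t.$$
So $\delta$ is a metric on $\partial X$ which is lower semicontinuous for the cone topology. For directions of one flat it is the Euclidean distance.

By analyticity, every piece of a totally geodesic submanifold extends to a complete one. In particular, the parallel set $P(H)=H\times Y$ of an affine subspace $H$ of a flat $F$ is complete, and $P(F)=F$. If $H$ is a hyperplane, then $Y$ contains no flat strip, and the flats in $P(H)$ are the products $H\times c$ with $c$ a geodesic of $Y$. By compactness of $M$, asymptotic rays in $Y$ then converge to each other, uniformly in terms of their initial distance.

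\begin{lem}\label{par}
Let $x\in F$. The directions $\th$ of $F$ with $P(x+\R\th)\ne F$ lie in finitely many hyperplanes. For distinct hyperplanes $H,H'$ through $x$, the sets $P(H)$ and $P(H')$ meet orthogonally along $F$.
\end{lem}
\begin{proof}
Let $H,H'$ be any subspaces through $x$. The distance to $P(H)$ is bounded, hence constant, on each parallel of $H'$. So the projection to $P(H)$ preserves $P(H')$, and $P(H)\cap P(H')=P(H+H')$. Thus the orthogonal projections onto the spaces $T_xP(H)$ commute and have a common eigenbasis. Both claims now follow from $P(F)=F$.
\end{proof}

For flats $F,F'$ and a vector $e$ of $F$, put
$$h(e)=h_{F,F'}(e)=\lim_{t\to\infty}d(x+te,F')/t.$$
This function is convex, homogeneous and 1-Lipschitz. For a unit vector $\th$ we have $h(\th)\le\delta(\th^+,\xi)$ for all $\xi\in\partial F'$, and $h(\th)=0$ exactly when $\th^+\in\partial F'$. We need a form of the Morse lemma for maximal flats; compare \cite{LaS}.

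\begin{lem}\label{morse}
There is $\mu\in(0,1)$ such that if $h\le\mu r$ on a Euclidean ball $B(e,r)$, then $h=0$ on $B(e,r/2)$.
\end{lem}
\begin{proof}
It is enough to find a zero of $h$ in every ball on which $h$ is small compared with the radius. For we may apply this to finitely many small balls, placed so that any choice of one point from each has $B(e,r/2)$ in its convex hull.

If this fails, there are flats $F_i,F_i'$ and balls $B_i\subset F_i$ of radius $R_i\to\infty$ on which $1<d(\cdot,F_i')\le o(R_i)$. Let $\psi_i$ be the projection of $B_i$ to the closed 1-neighbourhood of $F_i'$, and $\pi_i$ the projection to $F_i'$. The 1-Lipschitz map $\pi_i\psi_i$ is $o(R_i)$-close to an isometry $A_i$. By integration by parts, the mean of $\langle D(\pi_i\psi_i),DA_i\rangle$ tends to $m$. So the mean of $|D(\pi_i\psi_i)-DA_i|^2$ tends to zero. Centred at suitable points and moved by $\Ga$, the $\psi_i$ therefore subconverge to a 1-Lipschitz map of $\R^m$, at distance one from a flat, whose projection to that flat is an isometry. Its image is a parallel flat, which is impossible.
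\end{proof}

Let $C$ be a cap of radius $r$. For $\th\in C$ and $|e|\le r$ we have $h(e)\le h(\th)+h(e-\th)$. Lemma \ref{morse}, applied to $B(0,r)$, therefore gives
\begin{equation}\label{large}
F\ne F'\ \text{ and }\ h=0\text{ on }-3C\quad\Longrightarrow\quad h>\mu r\text{ on }C.
\end{equation}

\begin{lem}\label{ns}
Let $H\times c\subset H\times Y$ be a closed flat. An element $\ga$ of its translation lattice which moves $c$ forward has north-south dynamics on $\partial Y$, with attracting point $c^+$ and repelling point $c^-$. If $g\in\Ga$ preserves the splitting $H\times Y$ and fixes one end of $c$, then $g$ preserves $c$.
\end{lem}
\begin{proof}
The first claim holds because $c$ bounds no flat half-plane \cite[III.3.3]{Ba}. The displacement of $g$ is bounded along a ray of $c$. Conjugating $g$ by lattice elements which follow this ray gives only finitely many elements. So $g$ commutes with some $\ga$ as above, and preserves its unique axis $c$ in $Y$.
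\end{proof}

\noindent{\bf Subanalytic sets.} All subanalytic sets below are relatively compact. The class is closed under first-order definitions. Its members have finitely many components, finite volume, a frontier of smaller dimension, and analytic Whitney stratifications. Compact ones are neighbourhood retracts. The set of points where a subanalytic set is an analytic manifold is subanalytic. In a subanalytic family of compact sets the volumes are uniformly bounded, and the sets vary continuously off a set of parameters of smaller dimension. See \cite{BM,DM}.

\bigskip\noindent{\bf Topology.} We use the following facts on the dimension of compact metric spaces \cite{HW}. A countable union of compact sets of dimension at most $k$ has dimension at most $k$. A map from a $k$-cube to a space of smaller dimension has a fibre meeting two opposite faces. If $\dim Y\le k$, every map from a closed subset of $Y$ to $S^k$ extends to $Y$. If $\dim Y=k$, some map $(Y,Y_0)\to(I^k,\partial I^k)$ is non-zero on \v Cech cohomology in degree $k$. A closed set separating $S^k$ has dimension at least $k-1$.

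\section{Families of flats}

The pointed flats $(x,F)$, taken modulo $\Ga$, form a compact subanalytic subset $\F$ of the Grassmann bundle of $M$. A subset of $\F$ is {\em saturated} if membership depends only on $F$. Translation within flats is the restriction of an analytic flow on a frame bundle. Hence the set where a saturated set is a manifold, or where two saturated manifolds satisfy Whitney's conditions, is again saturated.

A {\em family} is a saturated subanalytic submanifold $V\subset\F$. Its flats in $X$ form a manifold $\V$, whose dimension $d$ we call the dimension of the family. A statement holds {\em generically} if it holds off a saturated subanalytic subset of smaller dimension. We write $\hat V$ for the space of triples $w=(x,F,\th)$ with $\th$ a unit direction of $F$, and use the same notation for lifts to $X$. The geodesic flow $g^t$ acts on $\hat V$.

\subsection{Jacobi fields}

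The tangent space $\J=T_F\V$ consists of normal fields along $F$ which are Jacobi fields along every line. So $|J|$ is convex on $F$. Every curve in $\V$ has a {\em normal} parametrisation, by isometries from $\R^m$ whose variation is normal to the flats. We use it to compare directions in different flats. The norm $\|J\|_x^2=\int_{B(x,1)}|J|^2$ is uniformly equivalent to the norm of the 1-jet of $J$ at $x$. In particular $\log\|J\|_x$ is coarsely Lipschitz in $x$, with uniform constants.

Let $\St(\th)$, or $\St(w)$, be the space of fields in $\J$ which are bounded along rays in the direction $\th$. Let $\Pa(\th)=\St(\th)\cap\St(-\th)$ be the space of fields which are parallel in this direction. Call $\th$ {\em regular} if $\Pa(\th)=0$. A hyperplane direction $H$ is a {\em wall} if the space $\Pa(H)$ of fields parallel along $H$ is non-zero.

The quadratic form
$$Q_w(J)=\langle J,\nabla_\th J\rangle(x)$$
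increases along the flow. By analyticity it increases strictly unless $J\in\Pa(\th)$. A field lies in $\St(w)$ exactly when $Q_{g^tw}(J)\le0$ for all $t$. So $\St$ has closed graph and upper semicontinuous dimension. On any complement of $\St(w)$, the form $Q_{g^tw}$ is positive definite for large $t$. Along a normally parametrised curve tangent to $\St(\th)$, the point $\th^+$ is constant.

\begin{lem}\label{gen}
The following holds for the generic flats of a family.

{\rm (a)} The non-regular directions form a closed nowhere dense set, which depends continuously on the flat.

{\rm (b)} If $\Pa(\th)\ne\J$, then some $J\notin\Pa(\th)$ stays at bounded distance from $\Pa(\th)$ in the norms $\|\cdot\|_{x+t\th}$, $t\ge0$.
\end{lem}
\begin{proof}
(a) The non-regular triples form a subanalytic set. If it had interior, $\dim\Pa$ would be constant and positive on an open set. The integral curves of $\Pa$ would give lines parallel to $\th$ outside $F$ for an open set of $\th$, contrary to Lemma \ref{par}.

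(b) Partition $\hat V$ into subanalytic manifolds $A$, invariant under translation in the flats, on which $\dim\Pa$ is constant. Over the generic flats, each $A$ submerges to $V$. Suppose that (b) fails at $w\in A$. Parallel Jacobi fields are annihilated by the curvature operator. So the distance in (b) is the norm of a Jacobi field with values in $L^2(B(x,1))$, and is convex in $t$. Hence after some time it is strictly increasing for every $J\notin\Pa$, and this remains true near $w$ in $A$. Along these orbits the volume element $\varrho(x,F)\,dF$ of $\|\cdot\|_x$ tends to infinity.

Let $d\th$ be the Hausdorff measure on the fibres of $A\to V$. The measure $\varrho\,dF\,dx\,d\th$ on $A$ is finite, by subanalyticity, and $g^t$ preserves $dF\,dx\,d\th$. This contradicts Fatou's lemma.
\end{proof}

\subsection{Stable leaves}

\begin{lem}\label{chart}
Let $A\subset\hat V$ be a submanifold which is invariant under translation in the flats. Suppose that $\dim\St=s$ on $A$ and that the normal variations in $\St$ are tangent to $A$. Then $A$ has local topological product charts whose plaques are the fibres of $w\mapsto w^+$. The plaques are $C^1$ of dimension $s+m$, tangent to $\St$ and to the translations, and vary continuously in the $C^1$ topology.
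\end{lem}
\begin{proof}
The tangent vectors of $A$ whose Jacobi field along the ray of $w$ is bounded form a continuous distribution of rank $s+m$. The endpoint $w^+$ is constant along its integral curves. The fields in a complement are eventually strictly increasing, so $w\mapsto w^+$ is injective on small transversals. In coordinates in which the distribution is nearly horizontal, Peano's theorem lifts every short path in the base. The end of the lift is determined by $w^+$, so it is independent of the path and continuous in the initial point.
\end{proof}

\begin{lem}\label{cone}
Every open subset of $\hat V$ on which $\dim\St$ is constant contains an open set on which $\St$ depends only on the flat.
\end{lem}
\begin{proof}
By Baire's theorem, it is enough to show that for a fixed flat $F$ every cap in the given set contains a smaller cap on which $\St$ is constant. Suppose not. We construct directions $\th_1,\dots,\th_{k+1}$ of $F$, where $k>\dim\hat V$. Fix $x\in F$ and put $w_i=(x,F,\th_i)$.

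Given $\th_i$, choose a small $r_i$, with $r_i\le\mu r_{i-1}/100$. Some $J\in\St(\th_i)$ is unbounded in a direction within $r_i/2$ of $\th_i$. By Lemma \ref{chart} there is a continuous family of maps $A_i^\tau$, defined near $w_i$ and preserving $w^+$, such that $A_i^0$ is the identity and the flats $F_i^\tau$ of $A_i^\tau w_i$ form a curve tangent to $J$. By Lemma \ref{morse} and compactness, there is $\th_{i+1}$ within $2r_i$ of $\th_i$ such that
$$h_{F,F_i^\tau}(\th_{i+1})>\mu r_i/4\quad\text{for arbitrarily small }\tau>0.$$
Let $R_i$ be a continuous map, defined near $w_i$, which turns each vector within its flat by at most $3r_i$ and takes $w_i$ to $w_{i+1}$. Put
$$W_i(\tau_1,\dots,\tau_i)=R_iA_i^{\tau_i}\cdots R_1A_1^{\tau_1}w_1.$$

Now choose $l_k,l_{k-1},\dots,l_1>0$, in this order. Take $l_i$ among the values of $\tau$ above, and so small that the inequalities already arranged persist. By lower semicontinuity we obtain
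$$\delta\big(W_i(\tau,0)^+,W_i(\tau',l_i)^+\big)>\mu r_i/4\qquad\text{for all }\tau,\tau'\in\textstyle\prod_{j<i}[0,l_j].$$
The later steps move each endpoint by at most $3\sum_{j>i}r_j<\mu r_i/8$. So $W_k:\prod[0,l_i]\to\hat V$ has no fibre meeting opposite faces. This contradicts $k>\dim\hat V$.
\end{proof}

\subsection{Standard families}

\begin{dfn}
A family is {\bf standard} if it has the following properties.

{\rm (1)} Each flat has finitely many walls, and $\J=\bigoplus_H\Pa(H)$. The walls and the spaces $\Pa(H)$ vary analytically.

{\rm (2)} The walls are constant along normally parametrised curves.

{\rm (3)} For each wall $H$ and each side of $H$, the fields in $\Pa(H)$ which are bounded on that side form a subspace of half the dimension.
\end{dfn}

By (1) and (2), the distribution $\Pa(H)$ is integrable, and its leaves consist of flats in one parallel set $P(H)$. So the summands in (1) are pointwise orthogonal, by Lemma \ref{par}. Our goal is the following result.

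\begin{prop}\label{main}
The generic flats of every family form a standard family.
\end{prop}

The proof is by induction on $d$, the case $d=0$ being trivial. It occupies sections 4 and 5.1, in which $V$ is a family of dimension $d>0$ and $s$ is the minimum of $\dim\St$ on $\hat V$. This minimum is attained on an open set, and $2s\le d$.

We first delete a set of smaller dimension and pass to a component. In this way we arrange that Lemma \ref{gen} holds for all flats of $V$, and that each of finitely many subanalytic conditions holds for all of its flats or for none. The conditions are (1), (2), and the analogue of (2) for the subspace
$$E_0=\{e:\text{ every }J\in\J\text{ is parallel along }e\}.$$
We also arrange that $E_0$, and the sets $P(H)$ if (1) holds, have constant dimension and vary analytically. One more requirement of this kind appears in Lemma \ref{two}.

\section{Closed flats}

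\subsection{Recurrence}

By induction, $Z=\overline V\setminus V$ is a finite union of standard families of dimension less than $d$. We choose these strata to be Whitney regular with respect to $V$ and to each other. For $z=(x,F,\th)\in\hat Z$, let $\kappa(z)$ be the negative index of $Q_z$ on the tangent space of its stratum. Then
$$\kappa(z)=\tfrac12\sum_{H\not\ni\th}\dim\Pa(H)<d/2.$$
By Whitney's condition (a), $\kappa$ is lower semicontinuous. So $Z_j=\{\kappa\le j\}$ is compact and subanalytic.

\begin{lem}\label{retract}
For every $\eta>0$ there is a neighbourhood $U$ of $Z_j$ with the following property. Let $D$ be a compact set of triples in $X$ such that $g^tD$ projects into $U$ for all large $t$. Then there are continuous maps $f_t$ from $D$ to compact metric spaces of dimension at most $j+m-1$ such that any given neighbourhood of
$$\{(w,w')\in D\times D:\delta(w^+,w'^+)\le\eta\}$$
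contains, for large $t$, all pairs with $f_t(w)=f_t(w')$.
\end{lem}
\begin{proof}
The walls cut the triples over each stratum into manifolds to which Lemma \ref{chart} applies. Their plaques have codimension at most $\kappa+m-1$. So the endpoints of all lifts of elements of $Z_j$ form a countable union of compact sets of dimension at most $j+m-1$.

Let $\rho:U\to Z_j$ be a retraction which moves points so little that its lift changes $\sigma$ by at most $\eta$. Put $f_t(w)=(\rho g^tw)^+$. If $f_t(w)=f_t(w')$, then $\sigma(g^tw,g^tw')\le\eta$. As $\sigma$ increases to $\delta$, the claim follows by compactness.
\end{proof}

Say that $F\in\V$ {\em returns along} a cap $C$ of regular directions if there are $t_k\to\infty$ and $\th_k\in C$ such that $(x+t_k\th_k,F,\th_k)$ converges modulo $\Ga$ to some $z\in\hat V$. The limit $z$ is regular, by Lemma \ref{gen}(a). If $\dim\St=s$ on $C$, then $Q$ has negative index at most $s$ along the orbit of $z$, and so $\dim\St(z)=s$.

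\begin{prop}\label{rec}
Some flat of $V$ returns along a cap on which $\dim\St=s$.
\end{prop}
\begin{proof}
Suppose not. By Lemma \ref{cone} we find a small open set of flats, continuously framed, and a cap $C$ with centre $\th_0$ and radius $r$, with the following properties for $\th\in4C$. The direction $\th$ is regular, $\dim\St(\th)=s$, and $\St^-=\St(-\th)$ has constant dimension and does not depend on $\th$. Moving the base points forward, we may assume that $Q$ has $d-s$ positive directions there.

Let $j$ be the largest integer with $j\le s$ and $j<d/2$. By Whitney's condition (a), all limit points of these rays lie in $Z_j$. Put $\eta=\mu r/100$. By Baire's theorem we can shrink the set of flats, without changing $C$, so that all the rays lie in the neighbourhood $U$ of Lemma \ref{retract} after a uniform time.

Fix one of the flats, $F$. We have $j\le\dim\St^-$ and $j+1\le d-s$. So we can choose a $j$-dimensional subspace of $\St^-$ and one further field which span a $(j+1)$-dimensional space meeting $\St(\th_0)$ trivially. Move $F$ first along a curve tangent to the further field, and then along the plaques of $\St^-$. After rescaling the parameters, this gives flats $F_{p,\tau}$, with $p\in[-1,1]^j$, $\tau\in[0,1]$ and $F_{0,0}=F$, such that:
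\begin{itemize}
\item[(i)] for $p\ne p'$, the flats $F_{p,\tau}$ and $F_{p',\tau}$ are distinct and share the directions $-3C$;
\item[(ii)] $h_{F,F_{p,\tau}}(\th_0)>0$ whenever $\tau>0$.
\end{itemize}
Put $B=[-1,1]^j\times C$, and identify $B\times[0,1]$ with the corresponding set of triples. Call two triples {\em related} if their endpoints are $\delta$-distant at most $\eta$. This is a closed relation. By (i) and (\ref{large}), related triples with the same $\tau$ have the same $p$, and their directions differ by at most $\eta$. So for some $\tau_0>0$, no point of $\{0\}\times\frac34C\times\{0\}$ is related to a point of $\partial B\times[0,\tau_0]$.

Let $\th_1\in\frac12C$, and let $C_1$ be the cap of radius $10\eta$ about $\th_1$. We claim that some point of $\{0\}\times C_1\times\{0\}$ is related to a point of $B\times\{\tau_0\}$. Otherwise, for small $\epsilon$, no point of $B_1=[-\epsilon,\epsilon]^j\times C_1$ at height $0$ is related to a point of
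$$L=(\partial B\times[0,\tau_0])\cup(B\times\{\tau_0\}).$$
Take $f=f_t$ from Lemma \ref{retract}, with $t$ large. Then $f(B_1\times\{0\})$ misses $f(L)$. The fibres of $f$ on $B\times\{0\}$ have diameter less than $\epsilon/4$ in $p$ and less than $2\eta$ in $\th$. A partition of unity gives a map $f(B\times\{0\})\to B$ which inverts $f$ up to errors of this size. Compose it with the map $B\to S^{j+m-1}$ which collapses the complement of $\frac12B_1$ to a point, and send $f(L)$ to that point. The resulting map extends over $f(B\times[0,\tau_0])$, whose dimension is at most $j+m-1$. We obtain a map $B\times[0,\tau_0]\to S^{j+m-1}$ which is constant on $L$ and has degree one on the bottom. This is impossible, and the claim follows.

So for each $\th_1\in\frac12C$, some flat $F_{p,\tau_0}$ has a direction in $C$ whose endpoint is within $11\eta$ of the endpoint of $\th_1$ in $F$. By (i) and (\ref{large}), $p$ is unique and locally constant in $\th_1$. Thus one flat $F'=F_{p,\tau_0}$ satisfies $h_{F,F'}\le11\eta$ on all of $\frac12C$. Lemma \ref{morse} gives $h_{F,F'}(\th_0)=0$, contrary to (ii).
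\end{proof}

\subsection{Closing}

\begin{prop}\label{close}
Suppose that a flat returns with limit $z$. Then there are closed flats $F_0\in\V$ arbitrarily near the flat of $z$. Each is preserved by an element $\ga\in\Ga$ which acts on $\J$ without eigenvalues of modulus one.
\end{prop}
\begin{proof}
{\em A fixed flat.} Let $o$ be the base point of $z$, and identify a small ball $\Sigma\subset\V$ about its flat with a ball in $\R^d$. Take two returns, the second much later than the first. They give $\ga\in\Ga$ and a flat $F_1$ such that $F_1$ and $\ga^{-1}F_1$ are both very near the centre of $\Sigma$.

Every flat in $\Sigma\cap\ga\Sigma$ contains a long segment which starts near $z$ and ends near $\ga z$. Since $z$ is regular, $Q$ increases by a definite amount along the first and last unit intervals. So, in our coordinates,
$$Q_z(\ga^{-1}J)-Q_z(J)\ge c\,(|J|^2+|\ga^{-1}J|^2),$$
where $c>0$ depends only on $z$. Hence $|\ga^{-1}J-J|\ge c'(|J|+|\ga^{-1}J|)$. The map $F'\mapsto\ga^{-1}F'-F'$ is therefore a local diffeomorphism on $\Sigma\cap\ga\Sigma$. The short segment from its value at $F_1$ to $0$ lifts without reaching the boundary. The lift ends at a flat $F_0=\ga F_0$, and the displayed inequality excludes eigenvalues of modulus one.

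Suppose that a subspace of directions depends analytically and equivariantly on the flat near $F_0$. Its derivative along normal variations is an equivariant linear map from $\J$ to a space on which $\ga$ acts isometrically. Hence
\begin{equation}\label{still}
\text{this derivative vanishes at }F_0.
\end{equation}
In particular $E_0$ is constant along all normally parametrised curves in $\V$.

\smallskip{\em The rotational part lies in $E_0$.} Replace $\ga$ by a power, so that its linear part on $F_0$ generates a dense subgroup of a torus $\T$. Let $E_1$ be the orthogonal complement of the fixed space of $\T$, and $\ell$ the direction of the axis. Write $\J=\J^s\oplus\J^u$, where the summands decay exponentially along $\ell$ and $-\ell$ respectively.

Let $v\in E_1$. By semicontinuity and minimality, $\dim\St$ is constant on $\T v$. So $\St(v)$ is recurrent under $\ga$, and is the sum of its intersections with $\J^s$ and $\J^u$. If $J\in\St(v')\cap\J^s$, then $\|J\|_{x+av'+b\ell}$ decays exponentially in $b$, uniformly in $a\ge0$. As $\log\|J\|$ is coarsely Lipschitz, $J$ is bounded along $v+\epsilon\ell$ once $|v-v'|$ is small compared with $\epsilon$. But the spaces $\St(v+\epsilon\ell)\cap\J^s$ decrease as $\epsilon\downarrow0$, so they equal $\St(v)\cap\J^s$ for small $\epsilon$. The same applies to $\J^u$. Thus $\St$ is locally constant, hence constant, on $\T v$. The convex cone spanned by $\T v$ contains $-v$, so $\St(v)=\Pa(v)$.

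Suppose that $J$ stays at bounded distance from $\Pa(v)$. Then $J=tI+O(1)$ along $v$, for some $I\in\Pa(v)$. For $I'\in\Pa(v)$ consider the function $\langle I',\nabla_vJ\rangle$. It is affine on $F_0$, being a component of the Killing form $\langle I',\nabla J\rangle-\langle\nabla I',J\rangle$. It is bounded by a multiple of $|I'|$, since $J$ grows linearly along $v$. So it vanishes when $I'$ lies in $\J^s$ or $\J^u$, and hence for $I'=I$. Thus $I=0$ and $J\in\Pa(v)$. Lemma \ref{gen}(b) now gives $\Pa(v)=\J$, so $E_1\subseteq E_0$.

\smallskip{\em The rotational part is trivial.} The flats in the component of $\V$ containing $F_0$ all lie in $P(E_0)=E_0\times Y_0$. The stabiliser $G$ of the component acts on their union with a bounded fundamental domain. By Auslander's theorem \cite[8.24]{R}, the closure of the image of $G$ in $O(E_0)\times\operatorname{Isom}(Y_0)$ has solvable identity component. The preimage $G_1$ of this component is normal in $G$. It is solvable, so it is finitely generated and virtually abelian \cite[II.7.8]{BH}.

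The elements which move points of a slice $E_0\times\{y\}\subset F_0$ into the fundamental domain have relatively compact image. They therefore lie in finitely many cosets of $G_1$, and the slice lies within bounded distance of a $G_1$-orbit. A power of $\ga$ centralises a subgroup of finite index in $G_1$ \cite[II.7.1]{BH}, and so fixes $\partial E_0$ pointwise. Hence $E_1=0$ and $F_0\subseteq\MIN(\ga)$.

Finally, $F_0$ is an isolated fixed point of $\ga$ in $\V$. By subanalyticity, only finitely many isolated fixed flats meet a given ball. The centraliser of $\ga$ permutes them and acts cocompactly on $\MIN(\ga)$. So $F_0$ is closed.
\end{proof}

Let $\Lambda\cong\Z^m$ be the translation lattice of such a flat. The moduli of its eigenvalues give a decomposition $\J=\bigoplus\J^\lambda$, with $\log\|J\|_x=\lambda(x)+o(|x|)$ on $\J^\lambda$, for non-zero linear forms $\lambda$. By convexity these fields are bounded on $\{\lambda\le0\}$ and parallel along $\ker\lambda$. So (1) holds at $F_0$, and (2) holds there by (\ref{still}). {\em Thus $V$ satisfies (1) and (2).}

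We call the unit vectors $\alpha=\lambda/|\lambda|$ the {\em roots} of $F_0$. Let $n_\alpha$ be the total dimension of the spaces $\J^\lambda$ with this direction.

\section{The characteristic submanifolds}

\subsection{Stable and unstable dimensions agree}

To prove (3) it is enough to show that $2s=d$. For then $\J=\St(\th)\oplus\St(-\th)$ at every regular direction, with summands of dimension $d/2$. Each $\Pa(H)$ splits accordingly, and (3) follows on comparing two chambers which are adjacent along $H$.

By Propositions \ref{rec} and \ref{close}, we may fix a closed flat $F_0$ as above with $\dim\St=s$ on an open set of directions. It suffices to show that $n_\beta=n_{-\beta}$ for each of its roots. For a root $\beta$, write $H=\beta^\perp$, $P(H)=H\times Y$ and $F_0=H\times c$, with $\dot c=\beta$. Regard the leaf $W$ of $\Pa(H)$ through $F_0$ as a manifold of geodesics in $Y$.

\begin{lem}\label{fold}
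For each root $\beta$ we have $\sum_{\alpha\ne\pm\beta}n_\alpha\langle\alpha,\beta\rangle\ge0$.
\end{lem}
\begin{proof}
Differentiating the family of parallel sets $P(H)$ extends the fields in $\bigoplus_{H'\ne H}\Pa(H')$ to normal Jacobi fields on all of $H\times Y$. The resulting space $\bar\J$ is $\Lambda$-invariant, and is the same for all flats of $W$ near $F_0$.

For a unit vector $\alpha\ne\pm\beta$, consider the directions of $F_0$ with $\beta\ge0$ and $\alpha\le0$. They form a subset of the join of $\partial H$ and $c^+$. Replace $c^+$ by $y\in\partial Y$, and let $\nu(y)$ be the dimension of the space of fields in $\bar\J$ which are bounded towards all the resulting points. The function $\nu$ is upper semicontinuous and $\Lambda$-invariant. On the half great circle from $\beta$ to $-\beta$ through $\alpha$, the number $\nu(c^+)$ counts the roots $\alpha'\ne\pm\beta$ with $\langle\alpha',\beta\rangle\le\langle\alpha,\beta\rangle$, with multiplicity. Likewise $\nu(c^-)$ counts those with $\langle\alpha',\beta\rangle\ge-\langle\alpha,\beta\rangle$.

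For generic $v\in H$, the space $\bar\J$ is the direct sum of the fields bounded along $v$ and those bounded along $-v$. So at every $c'\in W$ near $c$, each $\Pa(H')$ with $H'\ne H$ is the sum of the fields bounded on its two sides. By semicontinuity the two dimensions are the same as at $c$. Hence $\nu(c'^+)=\nu(c^+)$.

Since $\beta$ is a root, we can choose $c'$ with $c'^+\ne c^+$. By Lemma \ref{ns} its $\Lambda$-orbit accumulates at $c^-$, so $\nu(c^-)\ge\nu(c^+)$. Thus on each half great circle the distribution of $\langle\alpha',\beta\rangle$ dominates that of its negative. The lemma follows by summation.
\end{proof}

\begin{lem}\label{two}
If there are at least two walls, and $\beta$ and $-\beta$ are both roots, then $n_\beta=n_{-\beta}$.
\end{lem}
\begin{proof}
Let $\g$ be the Lie algebra of Killing fields of $Y$ which are tangent to $W$. Killing fields are determined by their 1-jets, and by analyticity the conditions on these are local. So the dimension of $\g c\subseteq T_cW$ is a subanalytic function of the flat and the wall. Our last requirement on $V$ is that it be locally constant. Then the $\g$-orbits foliate $W$ near $c$.

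Let $\Lambda^0$ be the identity component of the closure of $\Lambda$ in $\operatorname{Isom}(Y)$. Its Lie algebra lies in $\g$. So it preserves each leaf of this foliation and acts trivially on $T_cW/\g c$.

Suppose first that $\Lambda^0$ fixes no non-zero vector of $T_cW$. This is the case if it translates $c$. Then $T_cW=\g c$. Let $\nu(y)$ be the dimension of the space of fields in $\g$ which are bounded towards $y\in\partial Y$, so that $n_{\pm\beta}=\dim\g-\nu(c^\pm)$. The function $\nu$ is upper semicontinuous and invariant under $\Lambda$ and $\exp\g$. As $n_{-\beta}>0$, the group $\exp\g$ moves $c^-$. Lemma \ref{ns} then gives $\nu(c^+)\ge\nu(c^-)$, and equality follows by symmetry.

Otherwise $\Lambda^0$ is a compact torus, possibly trivial. Then $\Lambda$ contains a lattice $\Lambda'$ of $H$ whose image is dense in $\Lambda^0$. Let $W_0$ be the component through $c$ of the fixed set of $\Lambda^0$ in $W$. It has positive dimension, and
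$$T_cW=T_cW_0\oplus\g'c,\qquad\text{where }\g'=[\operatorname{Lie}\Lambda^0,\g].$$
The flats of $W_0$ form a component of the set of flats of $\V$ in $\MIN(\Lambda')$. The centraliser of $\Lambda'$ acts cocompactly on $\MIN(\Lambda')$. So the stabiliser $G$ of $W_0$ in this centraliser acts on their union with a bounded fundamental domain, and $W_0$ projects to a saturated subanalytic set. Its dimension is less than $d$, as there is a second wall. By induction and semicontinuity, the stable and unstable parts of $T_cW_0$ have equal dimension.

Now define $\nu$ using $\g'$. It is $G$-invariant. The group $G$ cannot preserve $c$, because the other flats of $W_0$ are not within bounded distance of $F_0$. By Lemma \ref{ns} it moves both ends of $c$. As before $\nu(c^+)=\nu(c^-)$, so the two parts of $\g'c$ have equal dimension too.
\end{proof}

Suppose that there are at least two walls, and put $\rho=\sum n_\alpha\alpha$. By Lemmas \ref{fold} and \ref{two}, every root $\beta$ satisfies
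$$\langle\rho,\beta\rangle\ge n_\beta-n_{-\beta}\ge0.$$
So every field outside $\Pa(\rho)$ grows exponentially along $\rho$. If $-\beta$ were not a root, then $\langle\rho,\beta\rangle>0$ and $\Pa(\rho)\ne\J$, contrary to Lemma \ref{gen}(b). Hence $n_\beta=n_{-\beta}$ for all roots. One case remains.

\begin{lem}\label{one}
If there is only one wall, then $2s=d$.
\end{lem}
\begin{proof}
Suppose that $u=d-s>s$. By Lemma \ref{gen}(b) we have $s\ge1$. Now $W$ is a whole component of $\V$. We orient its geodesics, and let $C$ be a cap about their direction. Call $c_0\in W$ {\em admissible} if it is a closed flat as in Proposition \ref{close} and $\dim\St(\dot c_0)=s$. Fix such a $c_0$, and an element $\ga_0$ translating it forward.

Let $L_0$ be the set of geodesics in $W$ with backward end $c_0^-$. Asymptotic rays converge uniformly, so $L_0$ is the unstable manifold of the hyperbolic fixed point $c_0$. It is diffeomorphic to $\R^u$ and closed in the space of all flats. Along it $\dim\St=s$ on $C$, and $Q\ge0$ on its tangent spaces for directions in $C$. By Lemma \ref{ns},
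$$\Sigma_0=\{c^+:c\in L_0\}\cup\{c_0^-\}$$
is a topological $u$-sphere in $\partial Y$. We define $\ga_1$, $L_1$ and $\Sigma_1$ in the same way for any other admissible $c_1$.

\smallskip{\em Step 1. If $z\in\hat Z$ is a limit, modulo $\Ga$, of triples in $L_0$ with directions in $C$, then $\kappa(z)\le s-1$.}

Suppose that $Q_z$ is negative definite on an $s$-dimensional subspace of the tangent space of its stratum. Let $r$ be the distance to this stratum. By Whitney's condition (a), near $z$ the tangent space of $V$ contains an $s$-dimensional subspace on which $Q$ is uniformly negative and $dr$ is nearly zero. By condition (b), it contains a unit vector on which $dr$ is nearly one. The tangent space of the set of pointed flats in $L_0$ has $Q\ge0$ and codimension $s$, so it is a uniformly transverse complement of that subspace. Hence the gradient of $r$ along $L_0$ is bounded below near $z$. Following it downwards we reach the stratum within a short distance. This is impossible, because $L_0$ is closed.

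\smallskip{\em Step 2. A compact set $D\subset L_0$ of flats which do not return along $C$ has dimension at most $s-1\le u-2$.}

Apply Lemma \ref{retract} to $Z_{s-1}$, with $\eta$ small compared with $\mu$ times the radius of $C$. By Step 1 and the countable sum theorem, we may assume that the rays of $D\times C$ lie in $U$ after a uniform time. By (\ref{large}), for large $t$ the fibres of $f_t$ are arbitrarily small in $D$ and have diameter less than $2\eta$ in $C$. Let $k=\dim D$, and take a cohomologically essential map $D\to I^k$. Its product with the identity of $C$ is essential in degree $k+m-1$, and it factors through $f_t$ up to a small error. So $k+m-1\le(s-1)+m-1$.

\smallskip{\em Step 3. Let $c\in L_0$ return along $C$. If $c^+=c'^+$ for some $c'\in L_1$, then $\Sigma_0$ and $\Sigma_1$ agree near this point. Further, there are admissible $c_1$, with $c_1^+$ arbitrarily near $c^+$, such that $\Sigma_0$ and $\Sigma_1$ agree near $c_1^+$.}

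Take a chart from Lemma \ref{chart} about the limit of the returns. The translates of $L_0$ and $L_1$ are closed and uniformly transverse to the plaques. So any of them which passes near the centre crosses all nearby plaques. At late returns, $c$ and $c'$ are both near the centre and in the same plaque. This gives the first claim. For the second, take $c_1$ from Proposition \ref{close}, close to $c$ at a late return.

\smallskip{\em Step 4.} For such a $c_1$, let $O$ be the interior of $\Sigma_0\cap\Sigma_1$ in $\Sigma_0$. By Steps 2 and 3, the frontier of $\overline O$ has dimension at most $u-2$, so it cannot separate $\Sigma_0$. Thus $\Sigma_0\subseteq\Sigma_1$, and the two spheres are equal. So $\ga_1$ preserves $\Sigma_0$.

If $c_1^+\ne c_0^+$, then $c_1^-\ne c_0^-$ by Lemma \ref{ns}, and $\ga_1^kc_0^-\to c_1^+$. By Steps 2 and 3, the points $c_1^+$ are dense in $\Sigma_0$. So a dense set of points of $\Sigma_0$ is joined to every other point of $\Sigma_0$ by geodesics in $W$. Geodesics with ends near $c_0^\pm$ exist and depend continuously on their ends \cite[III.3.1]{Ba}. The closure of $W$ therefore contains a disc of dimension $2u>d$, a contradiction.
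\end{proof}

This completes the induction and the proof of Proposition \ref{main}.

\subsection{The Enclosing Theorem}

By Proposition \ref{main}, a dense open subset of $\F$ is a finite union of connected standard families $V$, each open in $\F$. For such a family, $\Pa(H)$ contains all variations of $c$ in $P(H)=H\times Y$. So it has dimension $2(\dim Y-1)$, and its values at a point fill a space of dimension $\dim Y-1$. These spaces are orthogonal for different walls. The projection $V\to M$ therefore has constant rank $k=m+d/2$, and locally its image is a $k$-dimensional submanifold.

The regular triples form a manifold of dimension $d+2m-1=2k-1$, and they immerse into the unit tangent bundle of this submanifold. Its second fundamental form thus vanishes on an open set of vectors. By analyticity it is part of a complete totally geodesic submanifold $N\subseteq X$. By connectedness, $N$ contains all flats in a component of $\V$.

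An open set of geodesics of $N$ have at least $m$ independent parallel Jacobi fields in $N$. This is an analytic condition, so $N$ has rank at least $m$. Geodesics of minimal rank are dense, and are tangent to pieces of flats of that dimension \cite[\S2]{BBE}. These pieces extend, so $N$ is full.

The same reasoning shows that fullness is a local condition. So the tangent spaces of all full $k$-dimensional submanifolds form a subanalytic set $\mathcal T$ in a Grassmann bundle of $M$. By Lemma \ref{par} we can choose a vector $v$ in a flat of $\V$ in $N$ which is tangent to no other flat. Flats through vectors near $v$ are near this flat, so they belong to $\V$ and lie in $N$. Hence a full $k$-dimensional submanifold with a tangent space near that of $N$ at $v$ is $N$ itself.

The tangent spaces of $N$ therefore form a component of the set where $\mathcal T$ is a $k$-manifold. This component has finite volume. It is complete and its injectivity radius is bounded below, so it is compact. Thus $N$ has cocompact stabiliser.

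We have found finitely many orbits of full submanifolds with cocompact stabilisers. The flats which they contain form a closed and dense subset of $\F$, so they contain every flat. By Baire's theorem and analyticity, every full submanifold lies in one of them. So the maximal full submanifolds are among them. The statement about tori follows from the Flat Torus Theorem. This proves the Enclosing Theorem.

For the Corollary, recall that vectors tangent to closed flats are dense in a closed manifold of rank $m\ge2$ \cite{BBS}. By Lemma \ref{par}, each flat is the only flat through one of its vectors, so it is a limit of closed flats. If the flats fill a set of positive measure, then $X$ itself is full, and rank rigidity applies.

\section{Simplicial volume}

We may assume that $M$ is oriented, of dimension $n$. The idea of localising at one point comes from Connell and Wang \cite{CW}. The cocycle below is a smoothed form of Sullivan's Euler cocycle \cite{Su}.

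\begin{prop}\label{sv}
If $n\ge3$ and some point of $X$ lies on no flat plane, then $\|M\|>0$.
\end{prop}
\begin{proof}
The union of the flat planes is closed. After rescaling, there is a point $p$ such that $B(p,10)$ embeds in $M$ and meets no flat plane. Put $K=\Ga B(p,1)$ and $K'=\Ga B(p,2)$, and choose $o$ at distance at least $10$ from $\Ga p$.

The {\em defect} of a geodesic triangle is $\pi$ minus its angle sum. It does not increase on passing to the subtriangle cut off by a segment from a vertex. A non-degenerate triangle with zero defect extends to a flat plane. Compactness gives the following.
\begin{itemize}
\item[(a)] For each $\alpha>0$ there is $\kappa(\alpha)>0$ such that a triangle has defect at least $\kappa(\alpha)$ if it has a vertex in $K'$ with angle in $[\alpha,\pi-\alpha]$ and both adjacent sides of length at least one.
\end{itemize}
Fix $\alpha<\min(\pi/4,\kappa(\pi/4))$. Dropping a perpendicular from $x$ and applying (a) gives:
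\begin{itemize}
\item[(b)] If $x\in K'$ and $\angle_x(y,y')\ge\pi-\alpha$, then $d(x,[y,y'])\le1$.
\end{itemize}

Put $u_x(y)=\exp_x^{-1}(y)/\max(1,d(x,y))$. Let $\psi$ be a rotation invariant $n$-form of total integral one, supported in the $\epsilon$-ball of $T_xX$. Define
$$e_x(y_0,\dots,y_n)=\int_{[u_x(y_0),\dots,u_x(y_n)]}\psi,\qquad e=\int_Ke_x\,dx,$$
where the first integral is over the affine simplex. For given vertices the integrand has bounded support, and $e$ is a $\Ga$-invariant cocycle. On a fine triangulation of $X$, the sum of $e_x$ over all simplices is the degree of $u_x$ over the $\epsilon$-ball, which is one. So $\langle e,[M]\rangle=\operatorname{vol}B(p,1)>0$. It remains to show that, for small $\epsilon$, the cocycle is bounded on vertices $y_i\in\Ga o$.

In each component of $K$ where $e_x$ does not vanish identically, choose a point $x$ maximising $|e_x|$. We must bound the sum of these maxima. At each chosen point, $|\sum a_iu_x(y_i)|\le\epsilon$ for some probability vector $a$. Sort the points into boundedly many classes, so that one vector $a$ gives $|\sum a_iu_x(y_i)|\le2\epsilon$ throughout a class.

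Let $x\ne x'$ lie in one class. Along $[x,x']$, the derivative of the convex function $\sum a_id(\cdot,y_i)$ increases by at most $4\epsilon$. So the triangle $xx'y_i$ has small defect whenever $a_i\ge\sqrt\epsilon$. By (a), each such $u_x(y_i)$ is within angle $\alpha/2$ of $\pm u_x(x')$. Both signs occur, since the weighted sum is small. By (b), $x$ is within distance one of an edge $[y_i,y_j]$. This accounts for all but boundedly many of the chosen points.

Fix an edge $c=[y_i,y_j]$. Let $x_1,x_2,\dots$ be the chosen points near it, in order, and let $p_l\in K'$ be their projections to $c$. For a vertex $y$, the angle $\th(t)=\angle_{c(t)}(y_j,y)$ is non-decreasing. By (a), it lies in $[\alpha,\pi-\alpha]$ at only boundedly many $p_l$.

Let $q$ be the last $p_l$ at which $\th<\alpha$. For each earlier $p_l$, (b) shows that $[p_l,y]$ passes within distance one of $q$. So $[x_l,y]$ and $[x_l,y_j]$ both pass within distance two of $q$, and
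$$|u_{x_l}(y)-u_{x_l}(y_j)|\le \text{const}/d(x_l,q).$$
The same holds with $y_i$ in place of $y_j$ after the first $p_l$ at which $\th>\pi-\alpha$.

Let $D_l$ be the distance from $x_l$ to the set of these at most $2n+2$ transition points. With boundedly many exceptions, the vectors $u_{x_l}(y_0),\dots,u_{x_l}(y_n)$ lie in two clusters of diameter $O(1/D_l)$. Their simplex then has volume $O(D_l^{1-n})$. The $p_l$ are uniformly separated along $c$ and $n\ge3$, so $\sum_l|e_{x_l}|$ is uniformly bounded.
\end{proof}

\noindent{\it Proof of the Simplicial Volume Theorem.} If $X$ has a Euclidean factor, then $\Ga$ has a non-trivial normal abelian subgroup \cite{E}, and $\|M\|=0$ \cite{G}. Suppose that it has none. By \cite{BS} we have $m\le2$.

If $m=1$, then $\Ga$ is hyperbolic and $\|M\|>0$ \cite{Mi}. If $m=2$ and $X$ is not full, then $n\ge3$, and by the Enclosing Theorem the flat planes miss an open set. So Proposition \ref{sv} applies.

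If $m=2$ and $X$ is full, then by rank rigidity and \cite{E} there are two possibilities. Either $M$ is locally symmetric of non-compact type, and $\|M\|>0$ by \cite{Bu,LaSc}. Or a finite cover of $M$ is a product of two manifolds of dimension at least two with hyperbolic fundamental groups, and $\|M\|>0$ by \cite{Mi} and the product inequality \cite{G}.

Finally, a Euclidean factor makes the Ricci tensor degenerate at every point.\qed

\end{document}
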